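\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[lemma]
\newtheorem{definition}[lemma]{Definition}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\umps}{\textsc{umps}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\enc}[1]{\langle #1\rangle}
\newcommand{\BfPara}[1]{\smallskip\noindent\textbf{#1.}}

\title{Polynomial Hardness of Scheduling under\\ Non-Uniform Communication Delays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider makespan minimization for $n$ unit-size, precedence-constrained jobs on identical machines, where passing a result between machines takes time and jobs cannot be duplicated. Polylogarithmic approximations are known for uniform delays and, up to an additive term, for delays that are sums of job and machine parameters. For general delays, the known lower bounds were at most logarithmic, and polynomial hardness was known only under a conjecture about unique-machine scheduling.

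We prove that if the delay depends on the pair of jobs, then for some $\varepsilon>0$ there is no polynomial time $n^{\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$. This holds with unlimited machines, on layered DAGs, and with delays determined by the sending job. If the delay depends on the pair of machines, we prove that a polynomial factor is NP-hard, even when the delays are $\ell_1$ distances in the plane.

The first result rests on a theorem of independent interest: under the same assumption, Minimum Monotone Satisfying Assignment for \emph{formulas} is hard to approximate within a polynomial factor. Its proof is elementary and does not use the PCP theorem.
\end{abstract}

\section{Introduction}

When a computation is spread over several machines, a job may have to wait for data produced elsewhere. A scheduler must therefore weigh parallelism against communication. The approximability of this tradeoff appears in the lists of open scheduling problems of Schuurman and Woeginger~\cite{SW99} and Bansal~\cite{Ban17}. For a single uniform delay, polylogarithmic approximations are known~\cite{LR02,DKRTZ20,MRSSV20}.

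In applications the delay varies, both with the data being sent and with the link that carries it. Rajaraman, Stalfa, and Yang~\cite{RSY23} give asymptotic polylogarithmic approximations when each job and each machine contributes its own additive term. They ask where such guarantees end, and they leave open the case of metric delays between machines. For delays that depend on the pair of jobs, Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski, and Zhang~\cite{DKRSTZ22} prove nearly logarithmic hardness. This leaves room for a polylogarithmic approximation, although their conjecture on Unique Machine Precedence Scheduling (\umps) would imply polynomial hardness.

This paper proves polynomial hardness for both models under standard assumptions. Running all jobs on one machine is an $n$-approximation, so in both models the best achievable ratio is $n^{\Theta(1)}$.

\subsection{Overview of our results}

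\begin{definition}[Scheduling under Pairwise Delays]
The input is a DAG on $n$ unit-size jobs and a set of identical machines. A schedule gives each job $v$ one machine $\mu(v)$ and a start time $t_v\ge0$, so that jobs on a common machine do not overlap. Each arc $u\to v$ requires $t_v\ge t_u+1$, and if $\mu(u)\ne\mu(v)$ it requires $t_v\ge t_u+1+\rho$. Under \emph{job-job delays}, $\rho=\rho_{u,v}$. Under \emph{machine-machine delays}, $\rho=\rho_{\mu(u),\mu(v)}$. The makespan is $\max_v t_v+1$, and $\opt$ denotes its minimum.
\end{definition}

\BfPara{Job-job delays (Section~\ref{sec:job})}
With unlimited machines, this is the classical problem $\mathrm{P}\infty\mid\mathrm{prec},p_j=1,c_{jk}\mid C_{\max}$. A DAG is \emph{layered} if its jobs are arranged in layers and every arc goes from one layer to the next.

\begin{theorem}\label{thm:job}
There is a constant $\varepsilon>0$ such that scheduling under job-job delays has no polynomial time $n^{\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$. For every constant $\delta>0$, approximation within $2^{\log^{1-\delta}n}$ is NP-hard. Both statements hold when the number of machines is unlimited, the DAG is layered, and $\rho_{u,v}$ depends only on $u$ and takes one of three values, all at most $n$.
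\end{theorem}

The previous bounds were $(\log n)^{1-\delta}$ for jobs of arbitrary size~\cite{DKRSTZ22} and $(\log n)^{\gamma}$, for some $\gamma>0$, for unit jobs~\cite{GRT26}. Both assume that NP has no quasi-polynomial time algorithms. Under $\mathrm P\ne\mathrm{NP}$, constant factors had been excluded~\cite{GRT26}.

The delays in Theorem~\ref{thm:job} are job out-delays in the sense of~\cite{RSY23}, except that they are charged along arcs and not between all comparable jobs. That paper suggests that the arc version might be tractable on layered DAGs. The theorem rules this out for schedules without duplication.

\BfPara{Monotone formulas (Section~\ref{sec:formula})}
A \emph{monotone formula} is a rooted tree of $\wedge$ and $\vee$ gates of arbitrary fan-in whose leaves are variables. Its size is its number of leaves. A set $A$ of variables \emph{satisfies} the formula if setting exactly those variables to true does. We write $\val(\Psi)$ for the least size of a set satisfying $\Psi$.

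\begin{theorem}\label{thm:formula}
There is a constant $\varepsilon>0$ such that no polynomial time algorithm approximates $\val(\Psi)$ within $S^{\varepsilon}$ on monotone formulas $\Psi$ of size $S$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.
\end{theorem}

The restriction to formulas matters. Our scheduling reduction needs a cut problem in an undirected graph, which formulas provide and circuits with shared gates do not. Through Lemma~\ref{lem:cut}, the theorem also gives polynomial hardness for Minimum Label $s$-$t$ Cut on series-parallel graphs.

\BfPara{Metric delays (Section~\ref{sec:metric})}
For machine-machine delays we obtain NP-hardness, already for a simple class of metrics.

\begin{theorem}\label{thm:metric}
Scheduling under machine-machine delays is NP-hard to approximate within $n^{1/21}$. This holds when the machines are integer points in the plane, the delay is their $\ell_1$ distance, and the DAG has two layers.
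\end{theorem}

\subsection{Overview of our techniques}

\BfPara{From formulas to schedules (Section~\ref{sec:job})}
Messages sent at the same time cost one delay in total, however many there are. We divide the DAG into phases, one per variable, so that the makespan counts the phases in which any message is sent. Load forces certain jobs onto different machines, and the DAG is wired so that a set of phases can separate these jobs exactly when it satisfies the formula.

\BfPara{Commitments (Sections~\ref{sec:commit}--\ref{sec:compose})}
We encode a string by a light set of weighted variables, so that any test of the string can be run by a monotone formula. An arbitrary set of weight at most $1$ passes only tests that hold for one of $K$ fixed strings. Hashing the blocks of a string, and then encoding the hash values, nearly squares the length that can be encoded. Thus $\log\log N$ levels suffice for $N$ bits.

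\BfPara{A different scale at each level (Sections~\ref{sec:scales}--\ref{sec:amplify})}
With the same $K$ at all levels, the formula has size $K^{\Theta(\log\log N)}$ and gap at most $K$, which is not enough. However, the list size of a composed encoding can be much smaller than that of its components. We let the list size $K_d$ square with each step inward. The overheads of the levels outside level $d$ then multiply to only $K_d^{O(1)}$. So the gap of each level is polynomial in the number of leaves \emph{of that level}. Finally we substitute the formula into itself unevenly, recursing further below the variables whose gap is small. This equalizes the gaps and keeps the size polynomial in the gap.

\BfPara{Loops in the machine network (Section~\ref{sec:metric})}
We place machines along the lines of a coarse grid. A short schedule keeps communicating jobs close, so it maps a graph of jobs continuously into this grid. The way a loop winds around the holes of the grid is unaffected by small displacements, which lets us impose exact equations in a free group despite polynomial slack. A load argument produces two loops whose images do not commute. From these, the equations recover a satisfying assignment.

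\subsection{Related work}

\BfPara{Scheduling under communication delays}
The closest lower bounds are those of Davies et al.~\cite{DKRSTZ22} and of Guruswami, Ren, and Tang~\cite{GRT26}. Both go through \umps, which also reduces to the job-machine delay model~\cite{RSY23}. From~\cite{DKRSTZ22} we take the device of keeping jobs together by a prohibitive delay. If duplication is allowed and machines are unlimited, there is a $2$-approximation~\cite{PY90}.

\BfPara{Monotone satisfying assignments and label cuts}
Alekhnovich, Buss, Moran, and Pitassi~\cite{ABMP01} studied $\val(\Psi)$ and amplified gaps by substituting a formula into itself. Dinur and Safra~\cite{DS04} proved NP-hardness within $2^{\log^{1-o(1)}S}$. Polynomial factors were known under the projection games conjecture~\cite{Mos15} or a dense-versus-random conjecture~\cite{CMV23}. For label cut with $m$ edges, Zhang, Cai, Tang, and Zhao~\cite{ZCTZ11} give an $O(\sqrt m)$-approximation and $2^{\log^{1-o(1)}m}$ hardness. Our commitments draw on hash trees~\cite{Mer87} and on proof composition~\cite{AS98}, in particular its repeated use in~\cite{DHK15}. Soundness against short lists, proved without PCPs, appears in work of Barto and Kozik~\cite{BK22}.

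\BfPara{Topological obstructions}
Topology has been used to bound the stretch of graph retractions~\cite{HLMPRS19} and to prove hardness of approximating Lipschitz constants~\cite{BGM19}. Our load argument adapts the standard proof that grids have large treewidth (see~\cite{ST93}). Expressing a disjunction by commutators is a known device for equations in free groups (see~\cite{Mak84}).

\subsection{Discussion and open problems}

The polynomial factor in Theorem~\ref{thm:job} comes from a quasi-polynomial reduction, and we do not obtain it from $\mathrm P\ne\mathrm{NP}$ alone. A polynomial time version of Lemma~\ref{lem:gap} would suffice. We have not optimized any exponent.

Our reductions bypass \umps\ and say nothing about its approximability. They also do not apply to job-machine delays charged between all comparable jobs, or to schedules with duplication. Finally, Theorem~\ref{thm:metric} depends on cycles in the machine network, so it does not address the question of~\cite{RSY23} about tree metrics.

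\section{Job-Job Delays}\label{sec:job}

In this section we reduce monotone formulas to scheduling, losing a constant factor. The hard formulas come from the following lemma, which is proved in Section~\ref{sec:formula}. Logarithms are to base~$2$.

\begin{lemma}\label{lem:gap}
Given a 3CNF formula $\varphi$ of sufficiently large size $N$, one can compute in time $N^{O(\log N)}$ integers $g\ge N$ and $\tau\ge1$ and a monotone formula $\Psi$ of size at most $g^{437}$ such that $\val(\Psi)\le2\tau$ if $\varphi$ is satisfiable, and $\val(\Psi)\ge g\tau$ otherwise.
\end{lemma}

\subsection{From formulas to cuts}

We begin with the classical correspondence between formulas and series-parallel graphs.

\begin{lemma}\label{lem:cut}
From a monotone formula $\Psi$ of size $S$ one can build in polynomial time a connected multigraph $G_\Psi$ with two terminals and $S$ edges, each labeled by a variable, with the following property. A set $A$ satisfies $\Psi$ if and only if deleting the edges with labels in $A$ separates the terminals.
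\end{lemma}
\begin{proof}
A leaf becomes one edge between two terminals. Join the graphs of the children of an $\vee$ gate in series, and those of an $\wedge$ gate in parallel. The terminals of a series composition are separated exactly when those of some part are. The terminals of a parallel composition are separated exactly when those of all parts are.
\end{proof}

\subsection{The scheduling instance}

Let $\Psi$ have size $S$, and number the variables that occur in it $1,\dots,p$. Let $G$ consist of $S$ copies of $G_\Psi$ in series, all with the same labels, where copy $k$ has terminals $s_{k-1}$ and $s_k$. Orient the edges arbitrarily; the orientation only serves to name their endpoints.

\BfPara{Jobs} The \emph{core} jobs are:
\begin{itemize}
\item a job $(x,i)$ in layer $i$, for each vertex $x$ of $G$ and $0\le i\le3p$;
\item a barrier job $z_j$ in layer $3j$, for $0\le j\le p$;
\item a job $a_e$ in layer $3j-2$ and a job $b_e$ in layer $3j-1$, for each edge $e$ with label $j$.
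\end{itemize}
Let $c=O(S^3)$ be the number of core jobs. Each terminal $s_k$ also has a \emph{tail} of $c$ jobs $(s_k,i)$, in layers $3p<i\le3p+c$. Hence $n=(S+2)c=O(S^4)$.

\BfPara{Arcs} There is an arc $(x,i)\to(x,i+1)$ whenever both jobs exist. Each edge $e=(x,y)$ with label $j$ contributes the arcs
\[
z_{j-1}\to a_e\to b_e\to z_j,\qquad (x,3j-3)\to a_e,\qquad (y,3j-2)\to b_e .
\]
Every arc joins consecutive layers.

\BfPara{Delays} Arcs leaving a job $(x,i)$ have delay $n$. Arcs leaving a job $a_e$ have delay $c$. All other arcs have delay $0$.

\subsection{Bounding the makespan}

\begin{lemma}\label{lem:sched}
With $S+1$ or more machines, $c\cdot\val(\Psi)\le\opt\le c\,(\val(\Psi)+2)$.
\end{lemma}
\begin{proof}
Let $A$ satisfy $\Psi$. By Lemma~\ref{lem:cut}, deleting the edges with labels in $A$ leaves $s_0,\dots,s_S$ in distinct components. Put $\mu(x)=k$ if $x$ is in the component of $s_k$, and $\mu(x)=0$ if its component has no terminal. Assign the jobs $(x,i)$ to machine $\mu(x)$ and the barriers to machine $0$. For $e=(x,y)$, assign $a_e$ to $\mu(x)$ and $b_e$ to $\mu(y)$. An arc of positive delay now crosses machines only if it is $a_e\to b_e$ and the label of $e$ is in $A$. Run the core jobs one at a time, layer by layer, pausing for $c$ steps after layer $3j-2$ for each $j\in A$. Then run the tails in parallel. This is a valid schedule of length $c+c|A|+c$.

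For the lower bound, suppose a schedule has makespan $T<c\cdot\val(\Psi)$. Then $T<cS<n$, so no arc of delay $n$ crosses machines. Thus all jobs $(x,i)$ share a machine $\mu(x)$, and for $e=(x,y)$ the jobs $a_e$ and $b_e$ run on $\mu(x)$ and $\mu(y)$. The tails hold more than $T$ jobs, so $\mu(s_{k-1})\ne\mu(s_k)$ for some $k$. Let $A$ be the set of labels of edges $(x,y)$ with $\mu(x)\ne\mu(y)$. Every path from $s_{k-1}$ to $s_k$ uses such an edge, so $A$ satisfies $\Psi$ by Lemma~\ref{lem:cut}. Each $z_j$ starts after $z_{j-1}$, and at least $c$ steps later if $j\in A$. Hence $T\ge c|A|\ge c\cdot\val(\Psi)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:job}]
Apply the construction to the formula of Lemma~\ref{lem:gap}. By Lemma~\ref{lem:sched}, $\opt\le4c\tau$ if $\varphi$ is satisfiable, and $\opt\ge gc\tau$ otherwise. Since $n=O(g^{1748})$, we have $n^{1/2000}<g/4$ for large $N$. A polynomial time $n^{1/2000}$-approximation would therefore decide 3SAT in time $N^{O(\log N)}$.

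For the second statement we use the theorem of Dinur and Safra~\cite{DS04}: for every constant $\delta'>0$, it is NP-hard to approximate $\val(\Psi)$ within $2^{\log^{1-\delta'}S}$, even for formulas of depth three. Our reduction runs in polynomial time, has $n=O(S^4)$, and loses a factor of at most $3$. Take $\delta'=\delta/2$.
\end{proof}

\section{A Polynomial Gap for Monotone Formulas}\label{sec:formula}

In this section we prove Lemma~\ref{lem:gap} and Theorem~\ref{thm:formula}. Until the last step, variables have positive weights. We write $w(A)$ for the total weight of a set $A$, and $\val_w(\Psi)$ for the least weight of a set satisfying $\Psi$.

\subsection{Commitments}\label{sec:commit}

A \emph{test} on strings $y\in\{0,1\}^k$ is a formula $\psi$ with $\wedge$ and $\vee$ gates whose leaves are literals ``$y_i=v$'', with $v\in\{0,1\}$. Its number of leaves is $|\psi|\ge1$.

\begin{definition}
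A \emph{$(k,K)$-commitment} consists of a set $X$ of weighted variables, a set $A(y)\subseteq X$ for each $y\in\{0,1\}^k$, and a monotone formula $\enc\psi$ over $X$ for each test $\psi$, with two properties.
\begin{itemize}
\item \emph{Completeness.} If $\psi$ holds at $y$, then $A(y)$ satisfies $\enc\psi$.
\item \emph{Soundness.} Every $A\subseteq X$ with $w(A)\le1$ has a \emph{list} $\Lambda\subseteq\{0,1\}^k$ of size at most $K$ such that, for every test $\psi$, if $A$ satisfies $\enc\psi$ then $\psi$ holds at some $y\in\Lambda$.
\end{itemize}
A subset $Y\subseteq X$ has \emph{cost} $(\eta,M)$ if $w(A(y)\cap Y)\le\eta$ for every $y$, and for every $\psi$ at most $M|\psi|$ leaves of $\enc\psi$ are variables of $Y$.
\end{definition}

Note that the list depends on $A$ and not on the test.

\begin{lemma}\label{lem:base}
For all $k$ and $K$ there is a $(k,K)$-commitment whose variable set has cost $(1/K,\,2^k+1)$.
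\end{lemma}
\begin{proof}
Take a variable $x_y$ of weight $1/K$ for each string $y$. To avoid empty disjunctions, add a variable $x_\bot$ of weight $2$. Set $A(y)=\{x_y\}$ and $\enc\psi=x_\bot\vee\bigvee_{y:\psi(y)}x_y$. If $w(A)\le1$, then $x_\bot\notin A$, and $\{y:x_y\in A\}$ is a list of size at most $K$.
\end{proof}

\subsection{Composing commitments}\label{sec:compose}

Let $\F$ be the field with $Q=2^\ell$ elements, where $\ell\le k$. Identify $\F$ with $\{0,1\}^\ell$ through a basis over $\F_2$. For $z\in\F$ and $y\in\{0,1\}^k$, define
\[
H_z(y)=\sum_{i=1}^k y_i z^{i-1}.
\]
We use two facts. First, two distinct strings have equal hash values for fewer than $k$ choices of $z$. So for uniform $z$, the map $H_z$ fails to be injective on a fixed set of at most $K'$ strings with probability at most $kK'^2/(2Q)$.

Second, each bit of $H_z(y)$ is a parity of bits of $y$. Either value of such a parity is expressed by a test with at most $4k^2$ leaves, by the usual balanced recursion. Hence the condition ``$H_z(y)=a$'', together with prescribed values for at most $\ell$ bits of $y$, is a test with at most $4\ell k^2+\ell\le5k^3$ leaves.

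In the next lemma, the new list size $K$ is arbitrary. We will take it much smaller than $K'$.

\begin{lemma}\label{lem:compose}
Let $\C$ be a $(k,K')$-commitment. Let $r,\ell,K$ be positive integers with $r\ell\le k$ and $Q=2^\ell\ge4k^2K'^2$. Then there is an $(rk,K)$-commitment $\C^+$, whose variables are copies of the variables of $\C$ together with some new variables, such that:
\begin{enumerate}
\item[(a)] the set of new variables has cost $(4/K,\ Q^3)$;
\item[(b)] if $Y$ has cost $(\eta,M)$ in $\C$, then the union of its copies has cost $((r+4)\eta,\ Q^6M)$ in $\C^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write a string $y\in\{0,1\}^{rk}$ as blocks $y^1,\dots,y^r\in\{0,1\}^k$. Let $u_z(y)\in\{0,1\}^k$ be the concatenation of $H_z(y^1),\dots,H_z(y^r)$, padded with zeros. For $u\in\{0,1\}^k$ and $j\le r$, let $u[j]\in\F$ be the $j$th group of $\ell$ bits of $u$.

\BfPara{Variables} There are three kinds.
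\begin{itemize}
\item For $1\le j\le r$, a \emph{lower copy} $\C_j$ of $\C$, with unchanged weights. Its formulas are written $\enc\cdot_j$.
\item For $z\in\F$, an \emph{upper copy} $\C^z$ of $\C$, with weights multiplied by $4/Q$. Its formulas are written $\enc\cdot^z$.
\item For $z,z',b\in\F$, a new variable $x_{z,z',b}$ of weight $4/(Q^2K)$.
\end{itemize}
The set $A^+(y)$ consists of $A(y^j)$ in each $\C_j$, of $A(u_z(y))$ in each $\C^z$, and, for each pair $z,z'$, of the variable $x_{z,z',b}$ with $b=H_{z'}(u_z(y))$.

\BfPara{Formulas} For a literal ``$y^j_i=v$'', define
\begin{equation}\label{eq:read}
R_{z,z',b}(j,i,v)=\bigvee_{a\in\F}\Big(\enc{H_{z'}(u)=b\,\wedge\,u[j]=a}^z\ \wedge\ \enc{H_z(s)=a\,\wedge\,s_i=v}_j\Big).
\end{equation}
Here $u$ and $s$ name the $k$-bit arguments of the two tests. Let $\psi_{z,z',b}$ be obtained from a test $\psi$ by replacing each literal with its formula~\eqref{eq:read}, and set
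\[
\enc\psi^+=\bigwedge_{z,z'\in\F}\ \bigvee_{b\in\F}\big(x_{z,z',b}\wedge\psi_{z,z',b}\big).
\]

\BfPara{Costs} The set $A^+(y)$ contains $Q^2$ new variables, and $\enc\psi^+$ has $Q^3$ new leaves. This gives (a). The copies of $Y$ contribute weight at most $r\eta+Q(4/Q)\eta$ to $A^+(y)$. The formula $\enc\psi^+$ contains $Q^3|\psi|$ subformulas~\eqref{eq:read}, each made of $2Q$ encoded tests of size at most $5k^3$. So the copies of $Y$ occupy at most $10k^3Q^4M|\psi|\le Q^6M|\psi|$ leaves. This gives (b).

\begin{claim}
$\C^+$ is complete.
\end{claim}
\begin{proof}
Suppose $\psi$ holds at $y$. Fix $z,z'$ and put $b=H_{z'}(u_z(y))$, so that $x_{z,z',b}\in A^+(y)$. If $y^j_i=v$, then by completeness of $\C$ the set $A^+(y)$ satisfies the term $a=H_z(y^j)$ of~\eqref{eq:read}. Every true literal is thus replaced by a satisfied formula. The gates of $\psi$ are monotone, so $\psi_{z,z',b}$ is satisfied.
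\end{proof}

\begin{claim}
$\C^+$ is sound.
\end{claim}
\begin{proof}
Let $A$ have weight at most $1$ in $\C^+$. Let $A_j$ and $A^z$ be its parts in $\C_j$ and $\C^z$, weighed with the original weights $w$ of $\C$. Let $B_{z,z'}=\{b:x_{z,z',b}\in A\}$. For independent uniform $z,z'$, our choice of weights gives
\[
w(A_j)\le1,\qquad \mathbb E\,w(A^z)\le\tfrac14,\qquad \mathbb E\,|B_{z,z'}|\le\tfrac K4 .
\]
Let $\Lambda_j$ be a list of $A_j$. Let $\Lambda^z$ be a list of $A^z$ if $w(A^z)\le1$, and let it be empty otherwise. Consider the conditions
\begin{enumerate}
\item[(i)] $w(A^z)\le1$;
\item[(ii)] $|B_{z,z'}|\le K$;
\item[(iii)] $H_z$ is injective on each $\Lambda_j$, and $H_{z'}$ is injective on $\Lambda^z$.
\end{enumerate}
By Markov's inequality, (i) and (ii) each fail with probability at most $1/4$. The lists $\Lambda_j$ do not depend on $z$, and $\Lambda^z$ does not depend on $z'$. So (iii) fails with probability at most $(r+1)kK'^2/(2Q)\le k^2K'^2/Q\le1/4$. Fix $z,z'$ satisfying all three conditions.

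For $b\in B_{z,z'}$, define a string $y(b)$ as follows. Let $u(b)$ be the unique $u\in\Lambda^z$ with $H_{z'}(u)=b$. Let the $j$th block of $y(b)$ be the unique $s\in\Lambda_j$ with $H_z(s)=u(b)[j]$. Whenever no such string exists, use the zero string in its place. Put $\Lambda=\{y(b):b\in B_{z,z'}\}$. This set has size at most $K$ and was defined without reference to any test.

Suppose $A$ satisfies $R_{z,z',b}(j,i,v)$ through its term $a$, where $b\in B_{z,z'}$. By (i) and soundness of $\C$, some $u\in\Lambda^z$ has $H_{z'}(u)=b$ and $u[j]=a$, and some $s\in\Lambda_j$ has $H_z(s)=a$ and $s_i=v$. By (iii), $u=u(b)$ and $s$ is the $j$th block of $y(b)$. So the literal ``$y^j_i=v$'' is true at $y(b)$.

Now if $A$ satisfies $\enc\psi^+$, it satisfies $\psi_{z,z',b}$ for some $b\in B_{z,z'}$. Every literal whose replacement is satisfied is true at $y(b)$. Hence $\psi$ holds at $y(b)\in\Lambda$.
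\end{proof}
The two claims complete the proof of the lemma.
\end{proof}

\subsection{Choosing the scales}\label{sec:scales}

\begin{lemma}\label{lem:scales}
Given a 3CNF formula $\varphi$ of sufficiently large size $N$, one can compute in time $N^{O(\log N)}$ a weighted monotone formula $\Phi$, a partition of its variables into levels $X_0,\dots,X_D$, and integers $N\le g_0\le\dots\le g_D\le N^{O(\log N)}$ such that:
\begin{enumerate}
\item[(a)] if $\varphi$ is satisfiable, then some set $A$ satisfying $\Phi$ has $\sum_d g_d\,w(A\cap X_d)\le1$;
\item[(b)] if $\varphi$ is unsatisfiable, then $\val_w(\Phi)\ge1$;
\item[(c)] if $M_d$ is the number of leaves of $\Phi$ in $X_d$, then $\sum_d M_d\,g_d^{-109}\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D$ be the least integer for which $\nu=2^{2^D}$ is at least $N$. Then $\nu<N^2$. Define
\[
g_d=\nu^{3\cdot2^d},\qquad K_d=g_d^2,\qquad \lambda=3\log K_D=18\log^2\nu,\qquad k_d=\lambda\,2^{2^{D-d}}\qquad(0\le d\le D),
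\]
so that $K_{d+1}=K_d^2$. For $0\le d<D$, define
\[
r_d=2^{2^{D-d-1}},\qquad Q_d=K_{d+1}^3=K_d^6 .
\]
Let $\C_{(D)}$ be the $(k_D,K_D)$-commitment of Lemma~\ref{lem:base}. For $d=D-1,\dots,0$, obtain $\C_{(d)}$ from $\C_{(d+1)}$ by Lemma~\ref{lem:compose}, with $r=r_d$, $Q=Q_d$, and $K=K_d$. The first hypothesis holds because $r_d\log Q_d\le r_d\lambda=k_{d+1}$. The second holds because $4k_{d+1}^2\le4\lambda^2\nu\le K_{d+1}$. Since $r_dk_{d+1}=k_d$, the result is a $(k_d,K_d)$-commitment.

As $k_0\ge N$, we may regard $\varphi$ as a test on $k_0$ bits. Let $\Phi=\enc\varphi$ in $\C_{(0)}$. Let $X_d$ consist of all copies of the variables introduced in $\C_{(d)}$. Soundness of $\C_{(0)}$ gives (b).

When they are introduced, the variables of level $d$ have cost $(4/K_d,\,K_d^{18})$. For $d<D$ this is Lemma~\ref{lem:compose}(a). For $d=D$ it follows from $2^{k_D}=2^{2\lambda}=K_D^6$. They then pass through the compositions $e=d-1,\dots,0$. We have
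\[
\prod_{e<d}(r_e+4)\le\prod_{e<D}3r_e\le3^D\nu,
\qquad
\prod_{e<d}Q_e^6=\Big(\prod_{e<d}K_e\Big)^{36}\le K_d^{36}.
\]
By Lemma~\ref{lem:compose}(b), the set $X_d$ has cost $(4\cdot3^D\nu/g_d^2,\ g_d^{108})$ in $\C_{(0)}$. Now use $g_d\ge\nu^3$ and $|\varphi|\le\nu$. If $\varphi$ holds at $y$, then $A=A(y)$ satisfies $\Phi$, and the sum in (a) is at most $4(D+1)3^D/\nu^2\le1$. The sum in (c) is at most $(D+1)/\nu^2\le1$.

Finally, $g_D=2^{3\log^2\nu}=N^{O(\log N)}$. The fields, the number $2^{k_D}$ of strings in the base case, and the size of $\Phi$ are all polynomial in $g_D$. So $\Phi$ can be written down in time $g_D^{O(1)}$ by unfolding the definitions.
\end{proof}

\subsection{Equalizing the gaps}\label{sec:amplify}

Fix the output of Lemma~\ref{lem:scales} and put $g=g_D$. For $t\ge1/g$, we define a weighted formula $\Psi_t$ recursively. If $t\le1$, then $\Psi_t$ is one variable of weight $1$. If $t>1$, then for each level $d$ and each variable $x\in X_d$ of $\Phi$, take a copy of $\Psi_{t/g_d}$ on fresh variables, multiply its weights by $w(x)$, and substitute it for every occurrence of $x$ in $\Phi$. The recursion ends because every $g_d$ is at least $2$.

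\begin{lemma}\label{lem:amplify}
The size of $\Psi_t$ is at most $(tg)^{109}$. If $\varphi$ is satisfiable then $\val_w(\Psi_t)\le1/t$, and otherwise $\val_w(\Psi_t)\ge1$.
\end{lemma}
\begin{proof}
All three statements hold for $1/g\le t\le1$. For $t>1$ we use induction on the depth of the recursion, noting that $t/g_d\ge1/g$. By Lemma~\ref{lem:scales}(c), the size is at most $\sum_dM_d(tg/g_d)^{109}\le(tg)^{109}$.

Copies substituted for distinct variables of $\Phi$ have disjoint variable sets, so
\[
\val_w(\Psi_t)=\min_{A\text{ satisfies }\Phi}\ \sum_d w(A\cap X_d)\,\val_w(\Psi_{t/g_d}).
\]
If $\varphi$ is satisfiable, then $\val_w(\Psi_{t/g_d})\le g_d/t$, and Lemma~\ref{lem:scales}(a) bounds the minimum by $1/t$. Otherwise $\val_w(\Psi_{t/g_d})\ge1$, and the minimum is at least $1$ by Lemma~\ref{lem:scales}(b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $\tau\le g^{218}$ be the size of $\Psi_g$. Lower every weight that exceeds $1$ to $1$. This preserves both bounds on $\val_w(\Psi_g)$. Obtain $\Psi$ by replacing each variable $x$ with a conjunction of $\lceil g\tau\,w(x)\rceil$ fresh unweighted variables, using the same conjunction at every occurrence of $x$. The size of $\Psi$ is at most $g\tau^2\le g^{437}$. At most $\tau$ variables occur in $\Psi_g$, so
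\[
g\tau\cdot\val_w(\Psi_g)\le\val(\Psi)\le g\tau\cdot\val_w(\Psi_g)+\tau .
\]
Lemma~\ref{lem:amplify} now gives both bounds. All weights are powers of two with $\mathrm{polylog}(N)$ bits, and the construction takes time $g^{O(1)}=N^{O(\log N)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Lemma~\ref{lem:gap} gives a gap of $g/2$ on formulas of size $S\le g^{437}$. For large $N$ we have $S^{1/438}<g/2$, so $\varepsilon=1/438$ suffices.
\end{proof}

\section{Metric Machine-Machine Delays}\label{sec:metric}

In this section we prove Theorem~\ref{thm:metric}. We reduce from Positive 1-in-3 SAT, which is NP-complete~\cite[LO4]{GJ79}: given triples of Boolean variables, decide whether some assignment makes exactly one variable of each triple true. Let $h\ge2$ bound the numbers of variables and triples.

We use basic facts on fundamental groups and covers of graphs~\cite[Sections 1.3 and 1.A]{Hat02}. We also use the following properties of a free group~\cite[Chapter I]{LS77}, and write $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$.
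\begin{enumerate}
\item[(F1)] Every abelian subgroup is trivial or infinite cyclic.
\item[(F2)] Two elements that commute with a common nontrivial element commute with each other.
\item[(F3)] Two elements that do not commute form a basis of the subgroup they generate.
\end{enumerate}

\subsection{The scheduling instance}

\BfPara{Machines}
Put $L=5h$ and $B=41h^2$. Let $\Gamma$ be the graph on the integer points of $[0,(B-1)L]^2$ that have a coordinate divisible by $L$, with edges between points at distance $1$. It is a grid with $B$ rows and $B$ columns in which every edge has been subdivided into $L$ edges. The machines are the $O(h^5)$ vertices of $\Gamma$.

The girth of $\Gamma$ is $4L$. Two vertices at $\ell_1$ distance less than $L$ lie on a common line or on two perpendicular lines, so their distance in $\Gamma$ equals their $\ell_1$ distance. Let $o=(0,0)$. The edges outside a breadth-first tree rooted at $o$ define closed walks $\gamma_1,\dots,\gamma_{(B-1)^2}$ at $o$. These have length $O(BL)=O(h^3)$ and generate the free group $\pi_1(\Gamma,o)$.

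\BfPara{Discs}
Let $\omega$ be a closed walk of length $\ell$ at $o$, in a graph containing $\Gamma$, with vertices $\omega_i$ for $i\in\mathbb Z_\ell$. To \emph{fill} $\omega$, add new vertices $(i,t)$ for $i\in\mathbb Z_\ell$ and $0<t<\ell$. Write $(i,0)=\omega_i$ and $(i,\ell)=o$. Join $(i,t)$ to $(i,t+1)$ for $0\le t<\ell$, and to $(i+1,t)$ for $0<t<\ell$. We call the added part the \emph{disc} of $\omega$.

\BfPara{The job graph}
We build a graph $G$ starting from $\Gamma$. For each ordered pair $(\gamma,\gamma')$ of distinct generators, add the following gadget. For each variable $x$, attach at $o$ a new cycle $\xi_x$ of the same length as $\gamma$. Then fill the closed walks
\begin{align}
&[\xi_x,\gamma]\quad\text{and}\quad[\xi_x,\ \gamma'\xi_x\gamma^{-1}\gamma'^{-1}]&&\text{for each variable }x,\label{eq:var}\\
&\xi_x\xi_y\xi_z\gamma^{-1}&&\text{for each triple }(x,y,z).\label{eq:clause}
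\end{align}
There are $O(h^8)$ gadgets, each with $O(h)$ discs of size $O(h^6)$. So $W=|V(G)|+|E(G)|$ is $O(h^{15})$.

\BfPara{Jobs and delays}
The first layer has a job for each vertex of $G$. The second layer has a job for each edge of $G$, preceded by its two endpoints. For each vertex $v$ of the subgraph $\Gamma\subseteq G$, the second layer also has $W$ \emph{ballast} jobs, preceded by $v$. Hence $n=O(h^{20})$. The delay between machines $p$ and $q$ is $W\|p-q\|_1$, which is the $\ell_1$ distance between the points $Wp$ and $Wq$.

\subsection{Constructing a schedule from an assignment}

\begin{lemma}\label{lem:yes}
If the 1-in-3 instance is satisfiable, then $\opt\le4W$.
\end{lemma}
\begin{proof}
We construct a map $f:V(G)\to V(\Gamma)$ that fixes $\Gamma$ and sends adjacent vertices to adjacent or equal vertices. In the gadget of $(\gamma,\gamma')$, map $\xi_x$ along $\gamma$ if $x$ is true, and to $o$ if $x$ is false. Substituting $\gamma$ or $1$ for $\xi_x$ accordingly makes every word in~\eqref{eq:var} and~\eqref{eq:clause} trivial.

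So the image of each filled walk $\omega$, of length $\ell$, is null-homotopic. It lifts to a closed walk $p_0,\dots,p_{\ell-1},p_0$, possibly with pauses, in the universal cover of $\Gamma$. This cover is a tree. Root it at $p_0$, and let the root be its own parent. Define $f(i,t)$ as the projection to $\Gamma$ of the $t$th ancestor of $p_i$. This agrees with $f$ at $t=0$ and equals $o$ at $t=\ell$. Adjacent or equal vertices of the tree have adjacent or equal parents, so $f$ has the required property on the disc.

Run each vertex job $v$ on machine $f(v)$, one job at a time, during $[0,W]$. Run each edge job on the machine of one of its endpoints, one job at a time, during $[2W,3W]$. The delay from the other endpoint is at most $W$. Finally, for all $v\in V(\Gamma)$ in parallel, run the ballast of $v$ on machine $v$ during $[3W,4W]$.
\end{proof}

\subsection{Recovering an assignment from a schedule}

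\begin{lemma}\label{lem:no}
If $\opt\le hW$, then the 1-in-3 instance is satisfiable.
\end{lemma}
\begin{proof}
Fix a schedule of makespan at most $hW$, and let $f(v)$ be the machine of vertex job $v$. Every job runs within $\ell_1$ distance $h$ of each of its predecessors. So for each edge $uv$ of $G$ we have $\|f(u)-f(v)\|_1\le2h<L$, and $f(u)$ and $f(v)$ are joined by a path of length at most $2h$ in $\Gamma$. Sending each edge to such a path extends $f$ to a continuous map $G\to\Gamma$. It induces a homomorphism $f_*$ from $\pi_1(G,o)$ to the free group $\pi_1(\Gamma,f(o))$.

\begin{claim}\label{clm:fill}
Every filled walk $\omega$ has $f_*(\omega)=1$.
\end{claim}
\begin{proof}
A closed walk of length at most $4$ maps to a closed walk of length at most $8h<4L$. The latter is shorter than the girth, so it is null-homotopic. The disc of $\omega$ is tiled by such short walks, namely $(i,t),(i+1,t),(i+1,t+1),(i,t+1)$. Hence the images of its rows $t$ and $t+1$ are freely homotopic. Row $0$ is $\omega$, and the last row is constant.
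\end{proof}

\begin{claim}\label{clm:load}
There are generators $\gamma,\gamma'$ such that $f_*(\gamma)$ and $f_*(\gamma')$ do not commute.
\end{claim}
\begin{proof}
Suppose otherwise. By (F1), the subgroup $f_*(\pi_1(\Gamma,o))$ is trivial or infinite cyclic. Let $\widetilde\Gamma\to\Gamma$ be the connected cover corresponding to this subgroup. The restriction of $f$ to $\Gamma$ lifts to a map $\tilde f:\Gamma\to\widetilde\Gamma$. The graph $\widetilde\Gamma$ has at most one cycle, so deleting a suitable vertex $p$ leaves a forest.

Let the $i$th \emph{cross} be the union of row $i$ and column $i$ of $\Gamma$. The $B$ crosses are connected, and any two share a vertex. The same is true of their images under $\tilde f$. Either at least $B/2$ of these images contain $p$, or at least $B/2$ lie in the forest. In the second case they also have a common vertex, by the Helly property of subtrees. Projecting to $\Gamma$, we find a machine $q$ that lies in the images under $f$ of at least $B/2$ crosses.

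Edges map to paths of length at most $2h$, so each of these crosses has a vertex $v$ with $\|f(v)-q\|_1\le h$. A vertex lies in at most two crosses, so there are at least $B/4$ such vertices. Their ballast consists of at least $BW/4>10h^2W$ jobs, all of which run within distance $2h$ of $q$. Since $4h<L$, this ball meets at most one row and one column. It therefore contains at most $2(4h+1)\le10h$ machines. They can run at most $10h^2W$ jobs in time $hW$, a contradiction.
\end{proof}

Consider the gadget of the pair given by Claim~\ref{clm:load}. Put $\alpha=f_*(\gamma)$, $\beta=f_*(\gamma')$, and $\zeta_x=f_*(\xi_x)$. We show that $\zeta_x\in\{1,\alpha\}$ for every variable $x$.

Otherwise both $\zeta_x$ and $\theta=\zeta_x\alpha^{-1}$ are nontrivial. By Claim~\ref{clm:fill} and the first word of~\eqref{eq:var}, $\zeta_x$ commutes with $\alpha$, so $\theta$ commutes with both. By the second word, $\zeta_x$ commutes with $\beta\theta\beta^{-1}$. Then (F2) shows that $\theta$ commutes with $\beta\theta\beta^{-1}$. This is impossible if $\beta$ and $\theta$ form a basis, so by (F3) they commute. Now $\alpha$ and $\beta$ both commute with $\theta\ne1$, and hence with each other by (F2). This contradicts their choice.

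Declare $x$ true when $\zeta_x=\alpha$. If a triple has $j$ true variables, then Claim~\ref{clm:fill} and~\eqref{eq:clause} give $\alpha^{j-1}=1$. The element $\alpha$ is nontrivial, so it has infinite order by (F1). Thus $j=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
The instance is built in polynomial time. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, it is NP-hard to distinguish $\opt\le4W$ from $\opt>hW$. Since $n=O(h^{20})$, we have $n^{1/21}<h/4$ for large $h$.
\end{proof}

\end{document}
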